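\documentclass[12pt]{amsart}

\usepackage{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\QH}{\mathcal{Q}(H)}
\newcommand{\Fn}{\mathcal{F}_n(H)}
\newcommand{\Fone}{\mathcal{F}_1(H)}
\newcommand{\Fc}{\mathcal{F}^{\mathrm{c}}_n(H)}
\newcommand{\Fad}{\mathcal{F}^{\mathrm{ad}}_n(H)}
\newcommand{\Fen}{\mathcal{F}^{\mathrm{en}}_n(H)}
\newcommand{\Gn}{\mathcal{G}_n}
\newcommand{\Tn}{\mathcal{T}_n}
\newcommand{\Tone}{\mathcal{T}_1(H)}
\newcommand{\fA}{\mathfrak{A}}
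\newcommand{\fM}{\mathfrak{M}}
\newcommand{\triv}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ind}{ind}

\numberwithin{equation}{section}

\begin{document}

\title[Almost commuting Fredholm tuples]
{Path Components and Homotopy Groups of Almost Commuting Fredholm Tuples}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that two almost commuting Fredholm $n$-tuples on a separable
infinite-dimensional Hilbert space lie in the same norm-path component
exactly when their indices agree. This solves the deformation problem
of Douglas. More generally, these tuples form a classifying space for
the $K$-theory of compact spaces, as do the commuting Fredholm tuples,
while the commuting Taylor-invertible tuples form a weakly contractible
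space. The proof resolves an arbitrary tuple by modules built from the
Hardy space of the polydisc.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-introduction}

Throughout, $H$ is a complex Hilbert space that is separable and of
infinite dimension. We denote by $\B(H)$ its algebra of bounded
operators, by $\K(H)$ the ideal of compact operators, and by
$q:\B(H)\to\QH$ the quotient map onto the Calkin algebra. All spaces of
operators carry the norm topology, and $[X,Y]$ is the set of homotopy
classes of continuous maps from $X$ to $Y$.

The topology of the space of Fredholm operators is well understood.
Its path components are the level sets of the index
\[
 \ind U=\dim\Ker U-\dim\Ker U^*.
\]
Atiyah \cite{Atiyah} and J\"anich \cite{Janich} extended this fact to
families: over a compact Hausdorff space $X$, the homotopy classes of
families of Fredholm operators correspond to the elements of $K^0(X)$.
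Their theorem rests on that of Kuiper \cite{Kuiper}, by which the
invertible operators form a contractible space.

In several variables, invertibility is understood in the sense of
Taylor \cite{Taylor}, as exactness of the Koszul complex. Let
$n\geq1$. One calls $A=(A_1,\ldots,A_n)\in\B(H)^n$
\emph{almost commuting} when the elements $q(A_i)$ commute, and
\emph{Fredholm} when they also form a Taylor-invertible tuple in $\QH$.
Curto \cite{Curto} attached to such a tuple a single Fredholm operator
$B_A$, recalled in Section~\ref{sec-koszul}, and set
$\ind A=\ind B_A$. We shall study the spaces
\[
 \Gn(H)\subseteq\Fc\subseteq\Fn
\]
of commuting Taylor-invertible, commuting Fredholm, and almost
commuting Fredholm $n$-tuples, respectively. In particular, $\Fone$ is
the space of Fredholm operators.

The index is constant along paths in $\Fn$. The \emph{deformation
problem} of Douglas \cite{Douglas} is the question of whether it is the
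only obstruction to joining two tuples by such a path.

Earlier answers impose relations that involve adjoints. Douglas settled
the problem for the space $\Fen$ of essentially normal Fredholm tuples,
by means of Brown--Douglas--Fillmore theory; see
\cite[Theorem 7]{Curto}. A larger class is the space $\Fad$ of almost
doubly commuting Fredholm tuples, for which $[A_i,A_j^*]$ is required
to be compact only when $i\neq j$. Curto \cite[Theorem 9]{Curto} treated
the pairs in this class that have a semi-Fredholm coordinate. Recently
Li, Li and Wang \cite{LLW} proved that the index classifies the path
components of $\Fad$ for every $n$. They use Kasparov's technical
theorem to deform each tuple into $\Fen$, and their argument depends on
the fact that the $C^*$-algebras generated by the different $q(A_i)$
commute with one another.

For exactly commuting tuples, the connectedness of the invertible ones
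was investigated by Curto in \cite{CurtoConnected}. The commuting
theory is more rigid than that of one operator. For example, Gelca
\cite{Gelca} found commuting Fredholm pairs of index zero of which no
compact perturbation is a commuting invertible pair.

Our first theorem solves the deformation problem in full, with no
condition on adjoints. It also solves the corresponding problem for
commuting tuples.

\begin{theorem}\label{thm-components}
Let $n\geq1$ and $A,A'\in\Fn$. Then the following are equivalent:
\begin{enumerate}[(1)]
\item $\ind A=\ind A'$;
\item there is a norm-continuous path from $A$ to $A'$ in $\Fn$.
\end{enumerate}
If $A,A'\in\Fc$, the path can be chosen in $\Fc$. The index gives
bijections
\[
 \pi_0(\Fn)\longrightarrow\Z,\qquad \pi_0(\Fc)\longrightarrow\Z.
\]
\end{theorem}

This is the case of a one-point parameter space in the following
extension of the Atiyah--J\"anich theorem.

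\begin{theorem}\label{thm-classifying}
For every $n\geq1$ and every compact Hausdorff space $X$, the index of
the family $B_A$ gives bijections
\[
 [X,\Fn]\longrightarrow K^0(X),\qquad [X,\Fc]\longrightarrow K^0(X).
\]
The inclusion $\Fc\subseteq\Fn$ and the map $A\mapsto B_A$ from $\Fn$
to $\Fone$ are weak homotopy equivalences. Thus both spaces have the
weak homotopy type of $\Z\times BU$: their homotopy groups are $\Z$ in
even degrees and $0$ in odd degrees.
\end{theorem}

The same proof extends Kuiper's theorem.

\begin{theorem}\label{thm-kuiper}
For every $n\geq1$, each continuous map from a compact Hausdorff space
to $\Gn(H)$ is homotopic to the constant map $(1,0,\ldots,0)$. In
particular, $\Gn(H)$ is path connected and weakly contractible.
\end{theorem}

Our method is to regard a tuple as a module over a polynomial ring.
Homotopy classes of tuples add in short exact sequences, because an
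upper triangular tuple can be deformed to its diagonal part. To each
Fredholm operator $U$ we associate an explicit commuting Fredholm tuple
$\Gamma(U)$, by twisting the extension
\[
 0\longrightarrow H^2(\T^n)\longrightarrow L^2(\T^n)
 \longrightarrow L^2(\T^n)/H^2(\T^n)\longrightarrow0
\]
with $U$. The main step shows that, after scaling, every Fredholm tuple
has a finite resolution by modules homotopic to tuples of the form
$\Gamma(U)$. The proofs do not use the essentially normal or the almost
doubly commuting case. Our paths need not stay in $\Fad$ when their
endpoints do; for that conclusion one still needs \cite{LLW}.

Section~\ref{sec-koszul} collects the facts on Koszul operators and
families that we use. Section~\ref{sec-absorption} shows that adding a
trivial summand does not change a homotopy class. The resolution is
built in Section~\ref{sec-resolution}, and the three theorems are
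deduced from it in Section~\ref{sec-proofs}.

\section{Koszul operators and the index of a family}\label{sec-koszul}

\subsection{Koszul operators}
Let $\Lambda=\bigoplus_{k=0}^n\Lambda^k$ be the exterior algebra of
$\C^n$ with its usual inner product, and let $\iota_i$ be contraction
with the $i$th basis vector. For a tuple $a$ of endomorphisms of a
complex vector space $E$, put
\[
 d_a=\sum_{i=1}^na_i\otimes\iota_i\quad\text{on }E\otimes\Lambda.
\]
When the $a_i$ commute, $d_a$ is the differential of the Koszul complex
$K(a;E)$, whose term of degree $k$ is $E\otimes\Lambda^k$. A commuting
tuple is Taylor invertible if this complex is exact. A tuple in a
unital algebra is understood to act on that algebra by left
multiplication.

For a tuple $A$ of bounded operators on a Hilbert space $V$, the
self-adjoint operator $D_A=d_A+d_A^*$ is determined by its restriction
\[
 B_A:V\otimes\Lambda^{\mathrm{odd}}\longrightarrow
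     V\otimes\Lambda^{\mathrm{even}}.
\]
The next criterion is standard; compare \cite[Section 3]{Curto}.

\begin{lemma}\label{lem-exact}
Let $(E_\bullet,d)$ be a complex of finite length, consisting either of
Hilbert spaces and bounded maps, or of the right modules
$\mathfrak B^{m_k}$ over a unital $C^*$-algebra $\mathfrak B$ and
module maps. The complex is exact if and only if $d+d^*$ is invertible.
\end{lemma}

\begin{proof}
If $D=d+d^*$ is invertible, then $D^2=dd^*+d^*d$ commutes with $d$, and
$d^*D^{-2}$ is a contracting homotopy. Conversely, in an exact complex
of Hilbert spaces, $d$ maps $(\Ker d)^\perp$ bijectively onto $\Ker d$.
Hence $D$ is off-diagonal with invertible entries with respect to
$\Ker d\oplus(\Ker d)^\perp$. An exact complex of free modules of
finite length is contractible, so it remains exact in a faithful unital
representation of $\mathfrak B$. Then $D$ is invertible by the Hilbert
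space case and spectral permanence.
\end{proof}

Thus a commuting tuple $A$ is Taylor invertible exactly when $B_A$ is
invertible, and an almost commuting tuple is Fredholm exactly when
$B_A$ is Fredholm. Identifying the domain and the target of $B_A$ with
$H$ by fixed unitaries, we obtain a continuous map $\Fn\to\Fone$.

Write $H^2=H^2(\T^n)$, and let $S=(S_1,\ldots,S_n)$ be the tuple of
coordinate multiplications on $H^2$. For $n=1$, the complex $K(S;H^2)$
is the orthogonal sum of the constants in degree zero and the complex
given by the unitary $S_1:H^2\to S_1H^2$. Taking tensor products, we
get for every $n$ an orthogonal decomposition of complexes
\begin{equation}\label{eq-shift-complex}
 K(S;H^2)=\C\oplus K',
\end{equation}
where $\C$ consists of the constants in degree zero and $K'$ has a
bounded contracting homotopy. In particular, $\ind S=-1$.

\subsection{Families}
From now on $X$ is a fixed nonempty compact Hausdorff space. We use the
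theorems of Atiyah--J\"anich and Kuiper in the following form
\cite{Atiyah,Janich,Kuiper}.

\begin{theorem}\label{thm-classical}
The family index is a bijection $\ind:[X,\Fone]\to K^0(X)$. It takes
direct sums to sums, and $\ind U=[\Ker U]-[\Ker U^*]$ whenever
$\dim\Ker U(x)$ is locally constant. The set $[X,\mathcal G_1(H)]$ has
one element.
\end{theorem}

To treat the three spaces of tuples together, fix ideals
$J\subseteq I$, each of which is either $0$ or the ideal $\K$ of
compact operators. For a separable infinite-dimensional Hilbert space
$V$, put
\[
 \Tn(V)=\{A\in\B(V)^n:\ [A_i,A_j]\in J\text{ for all }i,j,\
          D_A\text{ is invertible modulo }I\}.
\]
The choices $(J,I)=(0,0)$, $(0,\K)$ and $(\K,\K)$ give $\Gn(H)$, $\Fc$
and $\Fn$, in that order. In each case $\Tone$ consists of the
operators that are invertible modulo $I$, and $[X,\Tone]$ is a group
under direct sum by Theorem~\ref{thm-classical}.

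A \emph{family} on $V$ is a continuous map $A:X\to\Tn(V)$. Transporting
it to $H$ by a unitary, we obtain a class $[A]$ in
\[
 \fM=[X,\Tn(H)].
\]
The class does not depend on the unitary, since the unitary group of
$H$ is path connected. Direct sum therefore makes $\fM$ a commutative
semigroup. The constant family $\triv=(1,0,\ldots,0)$ satisfies
$[\triv]+[\triv]=[\triv]$.

\section{An absorption lemma}\label{sec-absorption}

In this section we prove that $[\triv]$ is a neutral element of $\fM$.
We need the following part of Voiculescu's theorem \cite{Voiculescu};
see also \cite{Arveson}.

\begin{theorem}\label{thm-voiculescu}
Let $\D\subseteq\B(H)$ be a separable $C^*$-algebra containing $1$ and
$\K(H)$. Let $\rho$ be a unital representation of $\D$ on a separable
Hilbert space $V$ that vanishes on $\K(H)$. Then there is a unitary
$u:H\oplus V\to H$ such that $yu-u(y\oplus\rho(y))$ is compact for
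every $y\in\D$.
\end{theorem}

The passage from this theorem to a continuous path of unitaries in the
next proof follows Dadarlat and Eilers \cite{DadarlatEilers}; see also
\cite{HadwinLiu}.

\begin{lemma}\label{lem-summand}
For every family $A$ on $H$, there are a separable infinite-dimensional
Hilbert space $V$ and a continuous map $P:X\to\Gn(V)$ with
$[A]=[A]+[P]$.
\end{lemma}

\begin{proof}
The operators $A_i(x)$ form a norm-compact set. Together with $1$ and
$\K(H)$ they therefore generate a separable $C^*$-algebra $\D$. Let
$\rho:\D\to\B(V)$ be a countably infinite multiple of a unital
representation of $\D/\K(H)$ on a nonzero separable Hilbert space, and
put $P_i(x)=\rho(A_i(x))$. These operators commute for each $x$. By
spectral permanence, the image of $D_{A(x)}$ in $M_{2^n}(\D/\K(H))$ is
invertible. Hence $P(x)\in\Gn(V)$.

Apply Theorem~\ref{thm-voiculescu} to $\rho\oplus\rho\oplus\cdots$, and
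let $v_k:V\to H$ be the restriction of the resulting unitary to the
$k$th copy of $V$. The $v_k$ are isometries with orthogonal ranges.
The restrictions of a compact operator to these copies tend to zero in
norm, so $\|yv_k-v_k\rho(y)\|\to0$ for $y\in\D$. The formula
\[
 v_{k+\tau}=\sqrt{1-\tau}\,v_k+\sqrt\tau\,v_{k+1}
 \qquad(0\leq\tau\leq1)
\]
defines a norm-continuous path of isometries $(v_t)_{t\geq1}$ with
\begin{equation}\label{eq-asymptotic}
 \|yv_t-v_t\rho(y)\|\to0,\qquad \|v_t^*y-\rho(y)v_t^*\|\to0
 \qquad(y\in\D).
\end{equation}

Since $\rho$ has infinite multiplicity, there are $w_1,w_2$ in its
commutant such that $\xi\mapsto(w_1\xi,w_2\xi)$ is a unitary from $V$
onto $V\oplus V$. Then
\[
 u_t=\begin{pmatrix}1-v_tv_t^*+v_tw_1v_t^*\\ w_2v_t^*\end{pmatrix}
 :H\longrightarrow H\oplus V
\]
is unitary: it fixes $(v_tV)^\perp$ and maps $v_tV$ isometrically onto
$v_tV\oplus V$. By \eqref{eq-asymptotic}, we have
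$u_tyu_t^*\to y\oplus\rho(y)$ in norm for every $y\in\D$. The maps
involved are contractive in $y$, so the convergence is uniform on
compact subsets of $\D$. Consequently the families $u_tAu_t^*$,
extended by $A\oplus P$ at $t=\infty$, form a homotopy with parameter
interval $[1,\infty]$.
\end{proof}

\begin{lemma}\label{lem-absorption}
Every family $A$ satisfies $[A]+[\triv]=[A]$.
\end{lemma}

\begin{proof}
Take $P$ as in Lemma~\ref{lem-summand}. We apply Whitehead's rotation
to the first coordinate of $P\oplus P$. Suppressing $x$ from the
notation, put
\[
 P'=(P_2\oplus P_2,\ldots,P_n\oplus P_n).
\]
If an operator $b$ commutes with $P'$, the Koszul complex of $(b,P')$
is the mapping cone of $b$ acting on $K(P';V\oplus V)$. (For $n=1$,
the latter complex is $V\oplus V$ in degree zero.) Thus $(b,P')$ is
Taylor invertible exactly when $b$ induces an automorphism of the
homology of $K(P';V\oplus V)$. The set of such $b$ is closed under
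products. It contains $P_1\oplus1$, $1\oplus P_1$, and the scalar
$2\times2$ rotation matrices $R_\theta$. Hence it contains
\[
 b_\theta=(P_1\oplus1)R_\theta(1\oplus P_1)R_\theta^{-1}
 \qquad(0\leq\theta\leq\pi/2).
\]
We have $b_0=P_1\oplus P_1$ and $b_{\pi/2}=P_1^2\oplus1$. Putting
$Q=(P_1^2,P_2,\ldots,P_n)$, we obtain
\[
 [P]+[P]=[Q]+[(1,P_2,\ldots,P_n)]=[Q]+[\triv],
\]
where the last step scales $P_2,\ldots,P_n$ to zero. It follows that
\[
 [A]=[A]+[P]+[P]=[A]+[Q]+[\triv].
\]
The right-hand side is unchanged when $[\triv]$ is added to it.
\end{proof}

Thus $\fM$ is a commutative monoid, and we write $0=[\triv]$.

\section{Resolution by Hardy modules}\label{sec-resolution}

\subsection{Modules and their homotopy classes}
Consider the unital $C^*$-algebras
\[
 \fA=C(X,\B(H)/J),\qquad \overline{\fA}=C(X,\B(H)/I).
\]
The natural maps $C(X,\B(H))\to\fA\to\overline{\fA}$ are surjective,
and the same holds with $X\times[0,1]$ in place of $X$. For a separable
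infinite-dimensional Hilbert space $V$, let
$\underline V=C(X,\B(H,V)/J)$. Any unitary $H\to V$ identifies this
right $\fA$-module with $\fA$, so
\[
 \Hom_{\fA}(\underline V,\underline W)=C(X,\B(V,W)/J).
\]
We use one symbol for a continuous map $X\to\B(V,W)$ and for the
$\fA$-linear map it induces. A bar denotes the functor
$-\otimes_{\fA}\overline{\fA}$, and $\overline V=C(X,\B(H,V)/I)$ is its
value on $\underline V$.

Since $H\oplus H\cong H$, we have $\fA\oplus\fA\cong\fA$. Call a right
$\fA$-module $E$ \emph{stably free} if $E\oplus\fA\cong\fA$. Stably free
modules are projective and are closed under finite direct sums. If
$0\to E'\to E\to E''\to0$ is exact and $E,E''$ are stably free, then
the sequence splits, and $E'$ is stably free because
\begin{equation}\label{eq-stably-free}
 E'\oplus\fA\cong E'\oplus E''\oplus\fA\cong E\oplus\fA\cong\fA.
\end{equation}
These remarks apply equally to $\overline{\fA}$.

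From here on, a \emph{module} without further qualification is a right
module $M$ over $\fA[z_1,\ldots,z_n]$, that is, a right $\fA$-module
with a commuting tuple $z$ of endomorphisms. Kernels, cokernels and
exactness are meant in the purely algebraic sense. We call $M$
\emph{admissible} if it is stably free over $\fA$ and
$K(z;\overline M)$ is exact.

A family $A$ on $V$ defines a module $M_A=(\underline V,A)$. A matrix
over $\overline{\fA}$ is invertible exactly when it is invertible at
each point of $X$. By Lemma~\ref{lem-exact}, therefore, $M_A$ is
admissible, and every admissible module structure on $\underline V$
arises in this way.

\begin{proposition}\label{prop-classes}
Each admissible module $M$ has a class $[M]\in\fM$, depending only on
its isomorphism type, with the following properties.
\begin{enumerate}[(1)]
\item $[M_A]=[A]$ for every family $A$, the zero module has class $0$,
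and $[M\oplus M']=[M]+[M']$.
\item If $E$ is stably free, the class is constant on every line
segment in $\End_{\fA}(E)^n$ that consists of admissible module
structures.
\item If $0\to M'\to M\to M''\to0$ is an exact sequence of modules and
$M,M''$ are admissible, then $M'$ is admissible and $[M]=[M']+[M'']$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that $a\in\fA^n$ makes $\fA$ an admissible module. Every
lift of $a$ to $C(X,\B(H))^n$ is a family, and the lifts form a convex
set. They thus determine a class $[a]\in\fM$. Since paths can also be
lifted, $[a]$ is constant along continuous paths of such tuples.

Let $g\in\fA$ be invertible. By Whitehead's lemma, $g\oplus g^{-1}$ is
joined to the identity in $GL_2(\fA)$. Conjugating $a\oplus\triv$ by
this path gives
\[
 [gag^{-1}]+[\triv]=[a]+[\triv],
\]
and so $[gag^{-1}]=[a]$ by Lemma~\ref{lem-absorption}.

For a general admissible $M$, choose $a$ with
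$M\oplus M_{\triv}\cong(\fA,a)$ and set $[M]=[a]$. Any two choices of
$a$ are similar, so this is well defined. Statement (1) follows from
Lemma~\ref{lem-absorption} and the isomorphism
$M_{\triv}\oplus M_{\triv}\cong M_{\triv}$. For (2), use one
isomorphism $E\oplus\fA\cong\fA$ for the whole segment.

In (3), the sequence splits over $\fA$, and $M'$ is stably free by
\eqref{eq-stably-free}. The splitting also shows that
$0\to\overline{M'}\to\overline M\to\overline{M''}\to0$ is exact. The
long exact sequence of Koszul homology now gives admissibility of $M'$.
With respect to a splitting, the variables act on $M$ by the matrices
\[
 \begin{pmatrix}z_i'&tc_i\\0&z_i''\end{pmatrix}
\]
with $t=1$. For $0<t\leq1$, these matrices define a module isomorphic
to $M$, through conjugation by $t1\oplus1$. For $t=0$, they define
$M'\oplus M''$. Apply (1) and (2).
\end{proof}

\subsection{The model tuples}
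Put $L^2=L^2(\T^n)$ and $N=L^2\ominus H^2$. With respect to
$L^2=H^2\oplus N$, multiplication by the $i$th coordinate has the form
\begin{equation}\label{eq-bilateral}
 \begin{pmatrix}S_i&h_i\\0&Y_i\end{pmatrix}.
\end{equation}
We keep the symbols $S_i,h_i,Y_i$ for the tensor products of these
operators with an identity. Define modules
\[
 F(V)=\underline{H^2\otimes V},\qquad L(V)=\underline{L^2\otimes V},
\]
on which the variables act by coordinate multiplication. Let
$\nu:F(V)\to L(V)$ be the inclusion, which is a module map. Let
$\eps:H^2\otimes V\to V$ be evaluation at the origin, so that $\eps^*$
is the inclusion of the constants.

By \eqref{eq-shift-complex}, the homology of $K(z;F(V))$ is
concentrated in degree zero, where $\eps$ identifies it with
$\underline V$. A module map $\varphi:F(V)\to F(W)$ induces on this
homology the map
\[
 \varphi(0):=\eps\varphi\eps^*:\underline V\longrightarrow\underline W.
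\]
In particular, $(\psi\varphi)(0)=\psi(0)\varphi(0)$. In the same way,
the homology of $K(z;\overline{F(V)})$ is $\overline V$ in degree zero,
and $\varphi$ induces $\overline{\varphi(0)}$ on it. The complex
$K(z;\overline{L(V)})$ is exact, because $z_1$ acts invertibly.

For $\varphi$ as above, define a module $C(\varphi)$ by the exact
sequence
\begin{equation}\label{eq-pushout}
 0\longrightarrow F(V)\xrightarrow{(\varphi,-\nu)}F(W)\oplus L(V)
 \longrightarrow C(\varphi)\longrightarrow0.
\end{equation}
Write an element of $L(V)$ as $g=(g_+,g_-)$, according to
$L^2=H^2\oplus N$. The $\fA$-linear map
$(f,g)\mapsto(f+\varphi g_+,g_-)$ identifies $C(\varphi)$ with the free
$\fA$-module $\underline{H^2\otimes W}\oplus\underline{N\otimes V}$.
By \eqref{eq-bilateral}, the variables then act by
\begin{equation}\label{eq-model-action}
 z_i=\begin{pmatrix}S_i&\varphi h_i\\0&Y_i\end{pmatrix}.
\end{equation}

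For $U\in\B(H)$, define a tuple $\Gamma(U)$ on $L^2\otimes H$ by
\[
 \Gamma(U)_i=\begin{pmatrix}S_i\otimes1&h_i\otimes U\\
                            0&Y_i\otimes1\end{pmatrix}.
\]
It commutes exactly, since the operators \eqref{eq-bilateral} do.

\begin{lemma}\label{lem-model}
The formula $\kappa[U]=[\Gamma(U)]$ defines a homomorphism of monoids
\[
 \kappa:[X,\Tone]\longrightarrow\fM.
\]
If $\varphi:F(V)\to F(W)$ is a module map and $\overline{\varphi(0)}$
is invertible, then $C(\varphi)$ is admissible and its class lies in
the range of $\kappa$.
\end{lemma}

\begin{proof}
The sequence \eqref{eq-pushout} splits over $\fA$, so it stays exact
when the bar is applied. Its first map induces
$\overline{\varphi(0)}:\overline V\to\overline W$ on the Koszul homology
of the barred modules. If this map is invertible, the long exact
sequence shows that $C(\varphi)$ is admissible.

Now let $U:X\to\Tone$ be continuous. The module map $1\otimes U$ has
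value $U$ at the origin, and the variables act on $C(1\otimes U)$ by
$\Gamma(U)$. Hence $\Gamma(U)$ is a family. Since $\Gamma$ is continuous
and respects direct sums, $\kappa$ is well defined and additive. The
first coordinate of $\Gamma(1)$ is unitary. Scaling the other
coordinates to zero, and then joining that unitary to $1$, we find
$\kappa[1]=0$.

For the last assertion we may assume that $V=W=H$. Lift
$\varphi(0)\in\fA$ to a continuous map $U:X\to\B(H)$. Its values are
invertible modulo $I$. The module maps
\[
 \varphi_t=(1-t)\varphi+t(1\otimes U)\qquad(0\leq t\leq1)
\]
all satisfy $\varphi_t(0)=\varphi(0)$. Thus the $C(\varphi_t)$ are
admissible, and by \eqref{eq-model-action} they form a line segment of
module structures. Proposition~\ref{prop-classes} gives
$[C(\varphi)]=\kappa[U]$.
\end{proof}

\subsection{The resolution}
A commuting tuple $A$ of small norm is resolved by the Koszul complex
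of $S\otimes1-1\otimes A$. Resolutions by spaces of analytic functions
are a classical tool; see \cite{DouglasPaulsen,EschmeierPutinar}. For an
almost commuting tuple this sequence need not be a complex, even modulo
compact operators, because $1\otimes[A_i,A_j]$ is not compact unless it
is zero. We correct it with a slowly varying quasicentral approximate
unit, a device familiar from the Connes--Higson construction
\cite{ConnesHigson}.

\begin{lemma}\label{lem-free}
There is $\eta>0$, depending only on $n$, with the following property.
For every family $A$ on $H$ with $\|A_i(x)\|\leq\eta$ for all $i$ and
$x$, there is an exact sequence of modules
\[
 0\longrightarrow F(H\otimes\Lambda^n)\xrightarrow{\ \partial\ }\cdots
 \xrightarrow{\ \partial\ }F(H\otimes\Lambda^0)
 \longrightarrow M_A\longrightarrow0
\]
such that $\partial(0)=-d_A$.
\end{lemma}

\begin{proof}
We first construct continuous maps
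$\widetilde A_i:X\to\B(H^2\otimes H)$ that satisfy, at every point of
$X$ and for all $i,j$,
\begin{equation}\label{eq-tilde}
 \|\widetilde A_i\|\leq\|A_i\|,\qquad
 \widetilde A_i\eps^*=\eps^*A_i,\qquad
 [\widetilde A_i,\widetilde A_j]\in J,\qquad
 [\widetilde A_i,S_j]\in J.
\end{equation}
If $J=0$, take $\widetilde A_i=1\otimes A_i$.

Suppose that $J=\K$, and let $\D$ be the separable algebra used in the
proof of Lemma~\ref{lem-summand}. By \cite{Arveson}, $\K(H)$ has an
approximate unit $(f_m)_{m\geq1}$ of positive contractions with
$\|[f_m,y]\|\to0$ for all $y\in\D$. Insert $m$ equally spaced convex
combinations between $f_m$ and $f_{m+1}$, put $0$ at the start of the
sequence, and subtract each term from $1$. This gives positive
contractions $(r_k)_{k\geq0}$ with $r_0=1$ and $1-r_k\in\K(H)$, such that
\[
 \|r_{k+1}-r_k\|\to0,\qquad \|[r_k,y]\|\to0,\qquad \|r_kc\|\to0
\]
for all $y\in\D$ and $c\in\K(H)$. Let $\Pi_k$ be the finite-rank
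projection of $H^2$ onto the homogeneous polynomials of degree $k$, and
set
\[
 \widetilde A_i=\Bigl(\sum_{k\geq0}\Pi_k\otimes r_k\Bigr)(1\otimes A_i).
\]
The first factor is a fixed contraction. Hence $\widetilde A_i$ is norm
continuous in $x$, and the first two conditions in \eqref{eq-tilde}
hold. Using $\Pi_{k+1}S_j=S_j\Pi_k$ and $\Pi_0S_j=0$, we compute
\begin{align*}
 [\widetilde A_i,\widetilde A_j]
 &=\sum_{k\geq0}\Pi_k\otimes
   \bigl(r_k^2[A_i,A_j]+r_k[A_i,r_k]A_j-r_k[A_j,r_k]A_i\bigr),\\
 [\widetilde A_i,S_j]
 &=S_j\sum_{k\geq0}\Pi_k\otimes(r_{k+1}-r_k)A_i.
\end{align*}
Each sum is an orthogonal sum of compact operators whose norms tend to
zero, and is therefore compact. This proves \eqref{eq-tilde}.

By \eqref{eq-tilde}, the $b_i=S_i-\widetilde A_i$ are commuting module
endomorphisms of $F(H)$. So $K(b;F(H))$ is a complex of modules, with
terms $E_k=F(H\otimes\Lambda^k)$ and differential $\partial=d_b$. Since
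$\eps S_i=0$ and $\eps\widetilde A_i\eps^*=A_i$, we have
$\partial(0)=-d_A$.

To compute the homology, consider the complex of free $\fA$-modules
\begin{equation}\label{eq-enlarged}
 \cdots\longrightarrow E_3\xrightarrow{\ \partial\ }E_2
 \xrightarrow{(\partial,0)}E_1\oplus\underline H
 \xrightarrow{\ \partial+\eps^*\ }E_0\longrightarrow0,
\end{equation}
where $E_k=0$ for $k>n$. Call its differential $d$. If the
$\widetilde A_i$ are replaced by zero, then by
\eqref{eq-shift-complex} it is induced by a fixed exact complex of
Hilbert spaces, for which $d+d^*$ is invertible. Restoring the
$\widetilde A_i$ changes $d+d^*$ by at most $2n\eta$ in norm. For small
$\eta$, Lemma~\ref{lem-exact} thus shows that \eqref{eq-enlarged} is
exact.

It follows that $K(b;F(H))$ is exact in positive degrees. It also
follows that the map
\[
 \underline H\longrightarrow\Coker(\partial:E_1\to E_0)
\]
induced by $\eps^*$ is onto. This map is injective because every cycle
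in $E_1\oplus\underline H$ comes from $E_2$, and so has second
component zero. Finally,
\[
 S_i\eps^*-\eps^*A_i=b_i\eps^*
\]
takes its values in $\partial E_1$. Hence $\eps^*$ induces an
isomorphism of modules from $M_A$ onto the cokernel.
\end{proof}

The modules $F(V)$ are not admissible, so
Proposition~\ref{prop-classes} does not apply to this resolution. We
now use the exactness of $K(A;\overline H)$ to replace its terms by
admissible ones.

\begin{proposition}\label{prop-resolution}
For $A$ as in Lemma~\ref{lem-free}, there is an exact sequence of
modules
\[
 0\longrightarrow C(\varphi_n)\longrightarrow\cdots\longrightarrow
 C(\varphi_0)\longrightarrow M_A\longrightarrow0
\]
in which every $\overline{\varphi_k(0)}$ is invertible.
\end{proposition}

\begin{proof}
Write the resolution of Lemma~\ref{lem-free} as
$(F(V_\bullet),\partial)$. Since $\partial(0)=-d_A$ and $M_A$ is
admissible, the complex $(\overline V_\bullet,\overline{\partial(0)})$
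is exact. Let $Z_k\subseteq\overline V_k$ be its cycles. Then
$Z_0=\overline V_0$, $Z_n=0$, and there are exact sequences
\begin{equation}\label{eq-cycles}
 0\longrightarrow Z_k\longrightarrow\overline V_k
 \xrightarrow{\ \overline{\partial(0)}\ }Z_{k-1}\longrightarrow0
 \qquad(1\leq k\leq n).
\end{equation}
By \eqref{eq-stably-free} and induction, each $Z_k$ is stably free over
$\overline{\fA}$.

For each $k=0,\ldots,n-1$, add to the resolution the complex
$F(H)\xrightarrow{1}F(H)$, placed in degrees $k+1$ and $k$. The result
is again a resolution of $M_A$, and we keep the same notation for it.
The sequences \eqref{eq-cycles} remain exact, $Z_n$ remains zero, and
for $k<n$ the old $Z_k$ is replaced by $Z_k\oplus\overline{\fA}$. We may
therefore assume that $Z_k\cong\overline H$ for $0\leq k<n$.

Put $G_k=H$ for $1\leq k\leq n$, and $G_k=0$ for all other $k$. For
$1\leq k\leq n$, lift an isomorphism $\overline G_k\to Z_{k-1}$ through
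the surjection in \eqref{eq-cycles}, and then lift the result to a
continuous map $\sigma_k:X\to\B(G_k,V_k)$. For other $k$, put
$\sigma_k=0$. Then $\overline{\partial(0)\sigma_{k+1}}$ maps
$\overline G_{k+1}$ isomorphically onto $Z_k$, while $\overline{\sigma_k}$
maps $\overline G_k$ isomorphically onto a complement of $Z_k$ in
$\overline V_k$.

For $0\leq k\leq n$, let $W_k=G_{k+1}\oplus G_k$. These spaces are all
infinite dimensional, and the maps
\[
 \delta:W_k\longrightarrow W_{k-1},\qquad \delta(u,v)=(v,0),
\]
make $W_\bullet$ a contractible complex of Hilbert spaces. Hence
$F(W_\bullet)$ and $L(W_\bullet)$, with differential $1\otimes\delta$,
are exact complexes of modules. Define module maps
$\varphi_k:F(W_k)\to F(V_k)$ by
\[
 \varphi_k(u,v)=\partial(1\otimes\sigma_{k+1})u+(1\otimes\sigma_k)v.
\]
By the choice of the $\sigma_k$, each $\overline{\varphi_k(0)}$ is
invertible. Since $\partial^2=0$, we also have
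\[
 \partial\varphi_k(u,v)=\partial(1\otimes\sigma_k)v=\varphi_{k-1}(v,0),
\]
so $\varphi_\bullet$ is a chain map. The sequences \eqref{eq-pushout}
therefore assemble into a short exact sequence of complexes of modules
\[
 0\longrightarrow F(W_\bullet)\xrightarrow{(\varphi,-\nu)}
 F(V_\bullet)\oplus L(W_\bullet)\longrightarrow C(\varphi_\bullet)
 \longrightarrow0.
\]
As $F(W_\bullet)$ and $L(W_\bullet)$ are exact, $C(\varphi_\bullet)$ has
the same homology modules as $F(V_\bullet)$. These are $M_A$ in degree
zero and $0$ in all other degrees.
\end{proof}

\section{Proofs of the main theorems}\label{sec-proofs}

\begin{proposition}\label{prop-surjective}
For each of the three choices of $(J,I)$, the homomorphism
$\kappa:[X,\Tone]\to\fM$ is onto.
\end{proposition}

\begin{proof}
The domain of $\kappa$ is a group. Hence $\Ran\kappa$ is a subgroup of
the monoid $\fM$, with neutral element $0$.

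Let $A$ be a family on $H$. Since $D_{tA}=tD_A$ for $t>0$, scaling does
not change $[A]$, and we may assume that
Proposition~\ref{prop-resolution} applies. Break the resolution into
short exact sequences
\[
 0\longrightarrow M_{k+1}\longrightarrow C(\varphi_k)
 \longrightarrow M_k\longrightarrow0\qquad(0\leq k\leq n),
\]
with $M_0=M_A$ and $M_{n+1}=0$. By Lemma~\ref{lem-model},
Proposition~\ref{prop-classes}(3) and induction on $k$, every $M_k$ is
admissible, and
\[
 [M_k]+[M_{k+1}]=[C(\varphi_k)]\in\Ran\kappa.
\]
If $[M_{k+1}]\in\Ran\kappa$, we may add its inverse to both sides and
conclude that $[M_k]\in\Ran\kappa$. Descending from $[M_{n+1}]=0$, we
obtain $[A]=[M_0]\in\Ran\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-kuiper}]
Take $J=I=0$. The domain of $\kappa$ has one element by
Theorem~\ref{thm-classical}. Proposition~\ref{prop-surjective} then
gives $[X,\Gn(H)]=\{[\triv]\}$.
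\end{proof}

For the remaining theorems take $I=\K$, with $J$ equal to $0$ or $\K$.
The family index of $B_A$ defines an additive map $\ind:\fM\to K^0(X)$.

\begin{proposition}\label{prop-index}
For every continuous map $U:X\to\Fone$, we have
$\ind\Gamma(U)=\ind U$ in $K^0(X)$.
\end{proposition}

\begin{proof}
First let $s$ be the unilateral shift on $\ell^2$. The subspace
$H^2\otimes\Ker s^*$ reduces $\Gamma(s)$, and the restriction to it is a
copy of $S$. The isometry $(1\otimes s)\oplus1$ identifies $\Gamma(1)$
with the restriction of $\Gamma(s)$ to the orthogonal complement
$(H^2\otimes\Ran s)\oplus(N\otimes\ell^2)$. Since $\Gamma(1)$ is Taylor
invertible,
\[
 \ind\Gamma(s)=\ind S=-1.
\]

Now let $\xi$ be a vector bundle over $X$, realized as the range of a
projection $p\in C(X,M_m(\C))$. The family
\[
 U_p=s\otimes p+1\otimes(1-p)
\]
on $\ell^2\otimes\C^m$ has index $-[\xi]$. Moreover,
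\[
 B_{\Gamma(U_p)}=B_{\Gamma(s)}\otimes p+B_{\Gamma(1)}\otimes(1-p).
\]
The kernel and cokernel bundles of this family are
$\Ker B_{\Gamma(s)}\otimes\xi$ and $\Ker B_{\Gamma(s)}^*\otimes\xi$, so
its index is also $-[\xi]$. By Theorem~\ref{thm-classical}, the classes
$[U_p]$ generate the group $[X,\Fone]$. Both sides of the asserted
identity are homomorphisms on this group, and so they agree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-classifying}]
By Proposition~\ref{prop-index} and Theorem~\ref{thm-classical}, the
composite
\[
 [X,\Fone]\xrightarrow{\ \kappa\ }\fM\xrightarrow{\ \ind\ }K^0(X)
\]
is bijective. Since $\kappa$ is onto, both maps are bijective. This is
the first assertion. Equivalently, the map $\beta:A\mapsto B_A$ induces
a bijection $[X,\Tn(H)]\to[X,\Fone]$ for every compact Hausdorff $X$,
and in particular a bijection of path components.

It remains to pass from free to based homotopy classes. Let $A$ lie in
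a path component $\Omega$ of $\Tn(H)$, let $\Omega'$ be the component of
$B_A$ in $\Fone$, and let $k\geq1$. Under composition, $\Fone$ is a
topological monoid whose components form a group. Thus $\Omega'$ is
homotopy equivalent to a path-connected $H$-space, and the map
$\pi_k(\Omega',B_A)\to[\mathbb S^k,\Omega']$ that forgets the base point
is bijective. The map $\pi_k(\Omega,A)\to[\mathbb S^k,\Omega]$ is onto,
and it sends only the neutral element to the class of a constant map.
Since $[\mathbb S^k,\Omega]\to[\mathbb S^k,\Omega']$ is bijective, the
homomorphism
\[
 \beta_*:\pi_k(\Omega,A)\longrightarrow\pi_k(\Omega',B_A)
\]
is onto and has trivial kernel.

Hence $\beta$ is a weak homotopy equivalence on both $\Fc$ and $\Fn$,
and so is the inclusion between them. The last assertion follows from
the homotopy equivalence $\Fone\simeq\Z\times BU$ and Bott periodicity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-components}]
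Apply Theorem~\ref{thm-classifying} to a one-point space $X$. Then
$K^0(X)=\Z$, and the family index is Curto's index.
\end{proof}

We close with two consequences of Theorem~\ref{thm-components}. The
first applies, in particular, to Gelca's pairs. The second also uses
the results of \cite{LLW} that the index maps $\pi_0(\Fad)$ bijectively
onto $\Z$ and that $\pi_0(\Fen)\to\pi_0(\Fad)$ is a bijection.

\begin{corollary}
Every commuting Fredholm tuple of index zero is joined to
$(1,0,\ldots,0)$ by a norm-continuous path of commuting Fredholm tuples.
\end{corollary}

\begin{corollary}
The inclusions $\Fen\subseteq\Fad\subseteq\Fn$ induce bijections of path
components. In particular, every almost commuting Fredholm tuple can be
deformed within $\Fn$ to an essentially normal one.
\end{corollary}

\end{document}
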